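\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{theoi}{Theorem}
\newtheorem{coroi}[theoi]{Corollary}
\newenvironment{pf}{\noindent{\bfseries Proof:}}{\ \hfill $\Box$\medskip}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\cV{\mathcal{V}}
\def\cB{\mathcal{B}}
\def\cO{\mathcal{O}}
\def\End{\mathrm{End}}
\def\re{\mathrm{Re}\,}
\def\wt{\widetilde}

\begin{document}
\title{Linear Shafarevich Conjecture for Singular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A complex space is \emph{holomorphically convex} when it has a proper holomorphic map to a Stein space. Shafarevich asked whether the universal covering of a projective manifold always has this property. Two recent preprints \cite{O1,O2} give counterexamples, so a hypothesis on the fundamental group is needed. The most effective one has been linearity.

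Katzarkov treated nilpotent groups \cite{Kat1}. Reductive groups were handled by Katzarkov and Ramachandran for surfaces \cite{KR} and by Eyssidieux in all dimensions \cite{Eys}. Eyssidieux, Katzarkov, Pantev and Ramachandran then proved the conjecture for projective manifolds whose fundamental group embeds in $GL_n(\C)$ \cite{EKPR}.

Their theorem was extended to compact K\"ahler manifolds by Campana, Claudon and Eyssidieux \cite{CCE}. Deng, Yamanoi and Katzarkov proved the reductive case for normal projective varieties \cite{DYK}. Bakker, Brunebarbe and Tsimerman obtained the complex linear case for normal algebraic spaces, with a version for non-compact ones \cite{BBT}. For groups linear over a field of positive characteristic, Deng and Yamanoi settled the case of normal projective varieties of $\Gamma$-dimension at most two, and announced that they would remove this restriction \cite{DY}.

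All of these theorems assume normality. The problem of finding conditions for convexity on singular projective varieties is raised in the introduction of \cite{EKPR}. Without normality the situation changes in two ways. Every finitely presented group occurs, already for surfaces with simple normal crossings \cite{Sim3,KK}. Moreover convexity can fail for the group $\Z$: the universal covering of a nodal cubic is an infinite string of projective lines.

We prove that on a seminormal variety with linear fundamental group, chains of compact curves are the only obstruction. The variety may be reducible and of any dimension, and the group may be linear over any commutative ring. We also show that seminormality cannot be dropped.

The proof in \cite{EKPR} rests on period mappings of variations of mixed Hodge structure. These are not available here, because harmonic metrics on the pieces of a resolution need not glue. We use three substitutes.
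\begin{itemize}
\item Simpson's normal form \cite{Sim1} attaches to every complex local system a canonical loop of flat connections. Birkhoff factorization turns this loop into local holomorphic functions, and these descend to seminormal varieties. The factorization is that of Dorfmeister, Pedit and Wu \cite{DPW}; see also Daniel \cite{Dan}. The use of descent for local systems on singular spaces goes back to \cite{Sim3}.
\item A rationality lemma is deduced from the Galois action on the \'etale fundamental group and from Faltings' theorem. It is insensitive to singularities and to the coefficient ring. For related uses of Galois actions on spaces of characters, see \cite{EK}.
\item A direct estimate gives plurisubharmonic functions for local systems that are not semisimple.
\end{itemize}
These are combined with a Lefschetz argument modelled on those of Simpson \cite{Sim2}, Eyssidieux \cite{Eys} and \cite{BBT}. No earlier case of the Shafarevich conjecture is used.

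Section 1 contains the commutative algebra, and Section 2 the harmonic theory. Section 3 proves the rationality lemma. Section 4 shows that a disc on which all the harmonic data vanish lies in a compact subvariety of the covering. Section 5 constructs the Shafarevich morphism, proves the main theorem and gives the counterexample.

The rationality lemma needs algebraicity and the Lefschetz argument needs compactness. So we do not treat K\"ahler spaces or open varieties, and in those two directions our theorem does not contain \cite{CCE} or \cite{BBT}.

\subsection*{Notations}
\addcontentsline{toc}{subsection}{Notations}

A \emph{variety} is a reduced separated scheme of finite type over $\C$, possibly reducible. Throughout, $X$ is a connected complete variety and $\pi=\pi_1(X,x)$. The letter $Z$ denotes a connected projective manifold with a morphism to $X$, and $\wt Z$ is its universal covering. Rings of coefficients are commutative. We write psh for plurisubharmonic.

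On a \emph{seminormal} variety, every continuous function on a classical open set whose graph is analytic is holomorphic, and this property characterizes seminormality \cite{GT}. Normal varieties and varieties with normal crossings are seminormal.

A \emph{disc} is a holomorphic map from the unit disc. Any two points of a connected complex space are joined by a finite chain of discs. A germ of disc lifts through a proper surjective holomorphic map, after a ramified change of parameter.

An \emph{infinite chain} in a complex space is a sequence of compact irreducible curves, each meeting the next, whose union lies in no compact analytic subset. Unlike Napier \cite{Nap}, we do not ask that the union be closed. A holomorphically convex space contains no infinite chain, since a chain lies in one fiber of the proper map to a Stein space.

\subsection*{Statement of the Main Theorem}
\addcontentsline{toc}{subsection}{Statement of the Main Theorem}

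\begin{theoi}\label{main}
Let $X$ be a connected complete variety, $k$ a commutative ring, and $G$ a closed subgroup scheme of $GL_n$ over $\Z$. Let $H\subset\pi$ be the intersection of the kernels of all representations $\pi\to G(A)$, where $A$ runs over the commutative $k$-algebras. Put $\Gamma=\pi/H$ and $X_\Gamma=\wt X/H$.
\begin{itemize}
\item[{\bfseries (a)}] If $X$ is seminormal, $X_\Gamma$ is holomorphically convex if and only if it contains no infinite chain.
\item[{\bfseries (b)}] If $X$ is normal, $X_\Gamma$ contains no infinite chain, and hence is holomorphically convex.
\item[{\bfseries (c)}] With no hypothesis on the singularities, $X_\Gamma$ is Stein if and only if it contains no compact curve.
\end{itemize}
More generally, for any morphism $W\to X$ from a complete variety, the three statements hold with $W$ and $W_\Gamma=W\times_XX_\Gamma$ in place of $X$ and $X_\Gamma$.
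\end{theoi}

\begin{coroi}\label{univ}
Suppose that $\pi$ has a representation with finite kernel in $GL_n(A)$, for some commutative ring $A$. Then {\rm (a)}, {\rm (b)} and {\rm (c)} hold for the universal covering $\wt X$.
\end{coroi}

\begin{theoi}\label{example}
There is an irreducible projective surface with fundamental group $\Z^2$ whose universal covering contains no infinite chain and has only constant holomorphic functions.
\end{theoi}

\noindent{\bfseries Remarks.} {\em For $X$ smooth, $k=\C$ and $G_\Q$ reductive, part (b) is Theorem 1(a) of \cite{EKPR}. Part (a) goes beyond the results quoted above already for $k=\C$. The choice $k=\Z$ allows all coefficient rings at once, including fields of positive characteristic. Theorem \ref{example} shows that (a) fails without seminormality. We do not know whether it suffices in (a) to exclude chains whose union is closed.}

\section{Representations over commutative rings}

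\subsection{Specializations}

The functor $A\mapsto\mathrm{Hom}(\pi,G(A))$ is represented by a finitely generated ring $R_0$. Let $R$ be the image of $R_0$ in $R_0\otimes k$, and let $\rho_R:\pi\to G(R)$ be the tautological representation. Then $H=\ker\rho_R$, so $\Gamma\subset GL_n(R)$.

A \emph{specialization} over a ring $B$ is a representation obtained from $\rho_R$ by a homomorphism $R\to B$. It factors through $\Gamma$. By the definition of $R$:
\begin{equation}\label{spec}
\text{if $B\to B\otimes k$ is injective, every $\pi\to G(B)$ is a specialization.}
\end{equation}

A specialization over a non-archimedean local field is called \emph{non-archimedean}. A specialization over a finite dimensional $\C$-algebra $A$ gives a complex local system on $X$ with fiber $A^n$. Let $\cV$ be the class of these local systems, the zero one included. It is stable under finite direct sums and under $\mathrm{Aut}(\C)$. If some $A\ne0$ occurs, then $k\otimes\Q\neq0$, so \eqref{spec} applies to $A$.

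\subsection{Bounded subgroups}

A finitely generated subgroup of $\Gamma$ is \emph{bounded} if its image under every non-archimedean specialization is bounded. It is equivalent that all eigenvalues of its elements have absolute value $1$ in these specializations. We write $\Gamma_Z$ for the image of $\pi_1(Z)$ in $\Gamma$, which is defined up to conjugation.

\begin{lem}\label{integral}
Let $B$ be a finitely generated ring and $b\in B$. If $|b|\le1$ under every homomorphism from $B$ to a non-archimedean local field, then $b$ is integral over $\Z$.
\end{lem}

\begin{pf}
There are finitely many minimal primes and the nilradical is nilpotent, so we may assume that $B$ is a domain. Suppose that $b$ is not integral.

In characteristic $p$, the algebra $B\otimes_{\mathbb F_p[b]}\mathbb F_p(b)$ maps to a finite extension of $\mathbb F_p(b)$. Complete this field at a pole of $b$. In characteristic zero, $B$ has a homomorphism to a number field under which $b$ is not an algebraic integer. Indeed, any homomorphism will do if $b$ is algebraic, and otherwise $b$ can be sent to $1/N$ for all large $N$, by Chevalley's theorem. Complete at a finite place where $|b|>1$.
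\end{pf}

\begin{lem}\label{discrete}
Let $\Gamma'\subset\Gamma$ be finitely generated and bounded. The elements of $\Gamma'$ are integral over $\Z$ in $M_n(R)$. There is $V\in\cV$ such that $\Gamma'\to GL(V_x)$ is proper and the semisimplification of $V_x|_{\Gamma'}$ has discrete image.
\end{lem}

\begin{pf}
By Lemma \ref{integral}, the characteristic polynomials of the elements of $\Gamma'$ have coefficients integral over $\Z$. This gives the first claim.

Shirshov's theorem \cite[\S4.2]{Row} says that a ring satisfying a monic polynomial identity is a finite $\Z$-module if it has finitely many generators all of whose monomials are integral over $\Z$. So the subring $M\subset M_n(R)$ generated by $\Gamma'$ is a finite $\Z$-module.

By Krull's theorem, the ideals of finite codimension in $R\otimes\C$ intersect in zero. Hence $M\otimes\C$ embeds in $M_n(A)$ for some finite dimensional quotient $A$ of $R\otimes\C$. Take $V_x=A^n$. The torsion of $M$ is finite and $M$ modulo torsion is discrete in $\End(V_x)$, which gives properness. The kernel of the action of $M\otimes\C$ on the semisimplification is its radical. The radical is defined over $\Q$, so the image of $M$ is again discrete.
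\end{pf}

\section{Harmonic theory attached to $\Gamma$}

\subsection{The canonical loop of flat connections}

We recall the following from \cite[\S\S1--2]{Sim1}. A semisimple complex local system $U$ on $Z$ has a pluriharmonic metric. Its flat connection splits as $D=D'+D''$, where $D'=\partial+\theta_U^*$ and $D''=\bar\partial+\theta_U$ anticommute and have square zero. This is compatible with duals, tensor products and pull-backs. Moreover, by \cite[Lemma 2.2]{Sim1},
\begin{equation}\label{formal}
(\ker D',D)\subset(A^\bullet(Z,U),D)\quad\text{is a quasi-isomorphism.}
\end{equation}

Let $(V,D_V)$ be any complex local system on $Z$. A \emph{normal form} of $V$ is a smooth isomorphism with a graded semisimple local system $U=\bigoplus U_j$, under which
\[
D_V=D+\eta,\qquad \eta=\eta_1+\eta_2+\cdots,\qquad D'\eta=0.
\]
Here $\eta_m$ is a one-form with values in the endomorphisms of degree $m$. The next lemma is essentially \cite[\S3]{Sim1}.

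\begin{lem}\label{normal}
Every $V$ has a normal form. In any normal form, flat sections of $V$ are killed by $D'$.
\end{lem}

\begin{pf}
Split smoothly a filtration with semisimple quotients. This gives $D_V=D+\eta$, with $D\eta_m=-\sum_{0<j<m}\eta_j\wedge\eta_{m-j}$. Suppose $D'\eta_j=0$ for $j<m$. Then $D\eta_m\in\ker D'$. By \eqref{formal} in degrees $2$ and $1$, we have $\eta_m+Dt\in\ker D'$ for some endomorphism $t$ of degree $m$. The gauge transformation $1+t$ replaces $\eta_m$ by $\eta_m+Dt$ and fixes the lower terms. Induction gives a normal form.

If $s=\sum s_j$ is flat, then $Ds_j=-\sum_{m\geq1}\eta_ms_{j-m}$. By induction on $j$ the right side lies in $\ker D'$. By \eqref{formal} in degrees $1$ and $0$, so does $s_j$.
\end{pf}

Normal forms are stable under duals, tensor products and pull-backs. Applying the lemma to $\mathrm{Hom}$ bundles, we see that morphisms of local systems commute with $D'$. In particular $D'$ does not depend on the normal form. Neither do the forms
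\[
\theta_V=(D_V-D')^{1,0}=\theta_U+\eta^{1,0},\qquad \theta'_V=(D')^{0,1}=\theta_U^*.
\]
They commute with morphisms, tensor operations and pull-backs.

The operators $D'$ and $D_V-D'$ anticommute and have square zero. Separating types shows that $\theta_V$ is a holomorphic Higgs field on $(V,\bar\partial+\eta^{0,1})$, and that
\[
D^\lambda=D_V+(\lambda^{-1}-1)\theta_V+(\lambda-1)\theta'_V\qquad(|\lambda|=1)
\]
is flat. If $\theta_V$ vanishes along a disc, so does its diagonal part $\theta_U$, and therefore so does $\theta_V'$.

\subsection{Local holomorphic functions}

Let $V\in\cV$. Fix a flat frame of $V$ on $X_\Gamma$ and pull it back to every $Z_\Gamma$. In this frame $D^\lambda=d+\Omega_\lambda$. For $z\in Z_\Gamma$ let $P_z(y,\lambda)$ be the solution near $z$ of
\[
P^{-1}dP=\Omega_\lambda,\qquad P(z,\lambda)=1.
\]

In the Banach algebra of absolutely convergent matrix Fourier series in $\lambda$, every $P$ near $1$ factors uniquely as $P_-P_+$ with both factors near $1$. Here $P_+$ involves only non-negative powers of $\lambda$, and $P_--1$ only negative powers. The factors depend holomorphically on $P$. All this follows from the inverse function theorem. Let $f_z(y)$ be the coefficient of $\lambda^{-1}$ in $(P_z(y,\cdot))_-$.

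\begin{lem}\label{birkhoff}
We have $df_z=b\,\theta_V\,b^{-1}$ with $b$ a smooth invertible matrix. In particular $f_z$ is holomorphic. It vanishes wherever $P_z(y,\cdot)=1$.
\end{lem}

\begin{pf}
We have $P_-^{-1}dP_-=P_+\Omega_\lambda P_+^{-1}-dP_+\,P_+^{-1}$. Compare the coefficients of $\lambda^{-1}$, and let $b$ be the constant term of $P_+$. Then $df_z$ has type $(1,0)$. The last claim is clear.
\end{pf}

\subsection{Plurisubharmonic functions}

Along a disc with coordinate $t$ we put $\Delta=\partial_t\partial_{\bar t}$, and we measure one-forms by their coefficients in $dt$ and $d\bar t$. All constants below are independent of the disc.

\begin{lem}\label{psh}
Let $V$ be a complex local system on $Z$, with a hermitian metric. Let $\widehat Z\to Z$ be a connected covering on which $V$ is trivial. There is a smooth function $\varphi\ge0$ on $\widehat Z$ with $\Delta\varphi\ge|\theta_V|^2$ along every disc. On each sublevel set of $\varphi$, the Gram matrix of a flat frame of $V$ stays in a compact set of positive definite matrices.
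\end{lem}

\begin{pf}
As $Z$ is compact, we may use a normal form and the pluriharmonic metric of $U$. Let $u$ be the corresponding map from $\widehat Z$ to the symmetric space, and $o$ a point of that space. Since the curvature is non-positive, $\Delta d(u,o)^2\ge c|\theta_U|^2$.

A flat frame of $V$ adapted to the filtration gives a section $g=1+g_1+g_2+\cdots$ of $\End(U)$ on $\widehat Z$, with $g_m$ of degree $m$ and $Dg=-\eta g$. It carries flat frames of $U$ to flat frames of $V$. Since $D'\eta=0$,
\begin{equation}\label{gm}
Dg_m=-\eta_m-\sum_{0<j<m}\eta_{m-j}g_j,\qquad D'Dg_m=\sum_{0<j<m}\eta_{m-j}\wedge D'g_j .
\end{equation}

For a section $s$ of $\End(U)$ put $Q(s)=|D's|^2+|D''s|^2$ and $[s]=(1+|s|^2)^{1/2}$. Along a disc, write $D'Ds=e\,dt\wedge d\bar t$. Let $A\,dt$ be the Higgs field of $\End(U)$ and $\nabla$ its unitary connection. From $D'Ds=D'D''s=-D''D's$ we get
\[
\nabla_t\nabla_{\bar t}s=A^*As+e,\qquad \nabla_{\bar t}\nabla_ts=AA^*s+e.
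\]
Hence $\Delta|s|^2=Q(s)+2\re\langle e,s\rangle$. Since $\bigl|\partial_t|s|^2\bigr|^2\le2|s|^2Q(s)$, it follows that
\begin{equation}\label{boch}
\Delta[s]\ge\frac{Q(s)}{2[s]^3}-|e|.
\end{equation}

We construct by induction functions $\varphi_m$ with
\[
\varphi_m\ge1+d(u,o)^2+\sum_{1\le j\le m}|g_j|,\qquad
\Delta\varphi_m\ge|\theta_U|^2+\sum_{1\le j\le m}\bigl(Q(g_j)+|\eta_j|^2\bigr).
\]
For $\varphi_0$ take a large multiple of $1+d(u,o)^2$. Given $\varphi_{m-1}$, the second formula in \eqref{gm} shows that $|e|\le C\Delta\varphi_{m-1}$ for $s=g_m$. Put $N=[g_m]+(C+1)\varphi_{m-1}$. By \eqref{boch},
\[
\Delta \exp N\ge \exp N\Bigl(\frac{Q(g_m)}{2[g_m]^3}+\Delta\varphi_{m-1}\Bigr)\ge c\bigl(Q(g_m)+\varphi_{m-1}^2\Delta\varphi_{m-1}\bigr).
\]
By the first formula in \eqref{gm}, the last expression also bounds a fixed positive multiple of $|\eta_m|^2$. So a large multiple of $\exp N$ serves as $\varphi_m$.

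Let $\varphi$ be a large multiple of the last $\varphi_m$. On its sublevel sets $d(u,o)$ and $|g|$ are bounded. So is $|g^{-1}|$, because $g$ is unipotent. This gives the claim on Gram matrices.
\end{pf}

\subsection{Spectral forms}

Let $K$ be a non-archimedean local field, which we enlarge freely by finite extensions. The building $\cB$ of $GL_n(K)$ is the space of ultrametric norms on $K^n$. We use the following results from \cite{GS,Kat2,Eys}. For (H1) and (H2) see also \cite[Theorems A--C]{DM} and \cite[\S2]{Bak}. The formulation of (H4) is that of \cite{DY}. Let $\sigma:\pi_1(Z)\to GL_n(K)$ be a representation.
\begin{itemize}
\item[(H1)] If $\sigma$ is absolutely semisimple, there is an equivariant harmonic map $u:\wt Z\to\cB$. For any $\sigma$, an equivariant harmonic map is locally Lipschitz and minimizes energy. It remains harmonic after composition with a disc or pull-back by a morphism $Z'\to Z$.
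\item[(H2)] Off a closed set of measure zero, $u$ maps locally into an apartment $\R^n$, and $du=(\re\omega_1,\dots,\re\omega_n)$ with holomorphic one-forms $\omega_j$. Their elementary symmetric functions extend to holomorphic symmetric differentials on $Z$. The unordered family $\omega(u)=\{\omega_j\}$ is the same for all $\sigma$-equivariant harmonic maps. It becomes a family of global holomorphic one-forms on a generically finite cover of $Z$.
\item[(H3)] For $o\in\cB$, we have $\Delta d(u,o)^2\ge c|\nabla u|^2$ weakly along every disc.
\item[(H4)] There is a morphism $s_\sigma$ from $Z$ to a projective variety, which contracts a connected Zariski closed set $T$ if and only if $\sigma$ is bounded on $\pi_1(T)$. It is equivalent that $\sigma$ be bounded on the normalization of each component of $T$.
\end{itemize}

The \emph{spectral forms} of $\sigma$ are the members of $\omega(u)$, for $u$ a harmonic map attached to the semisimplification $\sigma^{ss}$. Their functoriality is known in various forms \cite{Eys,BBT}. We include the argument for the form that we need.

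\begin{lem}\label{funct}
Spectral forms commute with pull-back by any morphism $p:Z'\to Z$. Along every disc, the energy density of $u$ is $\sum|\omega_j|^2$, up to a fixed normalizing factor.
\end{lem}

\begin{pf}
Two norms $y,y'$ have a common orthogonal basis $(e_j)$. Let $\delta(y,y')$ be the vector of the numbers $\log(y'(e_j)/y(e_j))$ in decreasing order. Its Euclidean length is $d(y,y')$. The sum of its first $r$ entries is the logarithm of the norm of the identity of $\bigwedge^rK^n$ between the two induced norms.

For vectors in decreasing order, write $a\preceq b$ if each such partial sum of $a$ is at most that of $b$, with equality for $r=n$. Then $\delta$ satisfies the triangle inequality for $\preceq$. Also $a\preceq b$ implies $|a|\le|b|$, with equality only for $a=b$.

Almost every translate of a coordinate segment meets the singular set of $u$ in a null set. By the triangle inequality and continuity,
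\begin{equation}\label{major}
\re\omega(u\circ p)(v)\preceq\re\omega(u)(dp(v))
\end{equation}
for real tangent vectors $v$ at regular points of $u\circ p$.

Now take a small disc $c$, and generic translates $c_\epsilon\to c$. The energy of $u\circ c$ on a smaller disc is the limit of the energies of $u\circ c_\epsilon$. One inequality is lower semicontinuity. For the other, compare the minimizer $u\circ c_\epsilon$ with the map obtained by interpolating between $c$ and $c_\epsilon$ on an annulus of width $|\epsilon|$. This proves the claim on energy densities. Hence \eqref{major} is an equality for all $v$, and $\omega(u\circ p)=p^*\omega(u)$.

It remains to show the following. If $u'$ is harmonic and equivariant for a possibly non-semisimple $\tau$, then $\omega(u')$ consists of the spectral forms of $\tau$. Let $u''$ be harmonic for $\tau^{ss}$. Let $\mathrm{gr}:\cB\to\cB$ send a norm to its graded norm for a Jordan--H\"older flag of $\tau$. Operator norms decrease on subquotients, so $\delta(\mathrm{gr}\,y,\mathrm{gr}\,y')\preceq\delta(y,y')$. The map $\mathrm{gr}\circ u'$ is $\tau^{ss}$-equivariant, so the energies satisfy
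\[
E(u'')\le E(\mathrm{gr}\circ u')\le E(u').
\]
Conjugates of $\tau$ converge to $\tau^{ss}$. So for a suitable conjugate, any given finite set of elements acts as under $\tau^{ss}$ on a given bounded subset of $\cB$. The restriction of $u''$ to a fundamental domain therefore extends to a map equivariant for this conjugate, and $E(u')\le E(u'')$. Thus $\mathrm{gr}\circ u'$ is harmonic, with the same energy density as $u'$. The equality case of $\preceq$ and (H2) give $\omega(u')=\omega(\mathrm{gr}\circ u')=\omega(u'')$.
\end{pf}

It follows that $u$ is constant along any disc on which the spectral forms vanish. They vanish identically exactly when $\sigma$ is bounded. The spectral forms of a subrepresentation $\tau$ are among those of $\sigma$. Their sum is a holomorphic one-form whose real part represents $\log|\det\tau|\in H^1(Z,\R)$, up to a non-zero factor.

\subsection{Descent to singular varieties}

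Let $W\to X$ be a morphism from a complete variety. Let $\nu:Y\to W$ be surjective, with $Y$ a finite disjoint union of projective manifolds. We also write $\nu$ for $Y_\Gamma\to W_\Gamma$. A compact analytic subset of $W_\Gamma$ or $Y_\Gamma$ is finite over $W$ or $Y$, hence is a complete variety.

Fix $V\in\cV$. Fix a non-archimedean specialization $\sigma$ whose spectral forms $\omega_1,\dots,\omega_n$ are single valued on $Y$. For $y\in Y_\Gamma$, let $h_{j,y}$ be the local primitive of $\omega_j$ vanishing at $y$.

\begin{lem}\label{descent}
Let $F\subset W_\Gamma$ be a compact analytic subset. There are continuous functions $P_F$, $f_{V,F}$, $f_{\sigma,F}$ near $F$ whose pull-backs have, at every $y\in\nu^{-1}(F)$, the germs
\[
P_y,\qquad f_y,\qquad \Bigl(\sum_jh_{j,y}^m\Bigr)_{1\le m\le n}.
\]
If $W$ is seminormal, $f_{V,F}$ and $f_{\sigma,F}$ are holomorphic.
\end{lem}

\begin{pf}
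On a projective resolution of a component of $\nu^{-1}(F)$, the local systems $V$ and $\sigma$ are trivial. By functoriality $\Omega_\lambda$ and the $\omega_j$ vanish there. So $P_y=1$ and $h_{j,y}=0$ on $\nu^{-1}(F)$ near $y$. The germs at nearby points of $\nu^{-1}(F)$ therefore agree, and they define functions on a neighborhood of this compact set.

Let $Y_1\to Y\times_WY$ be a surjection from a finite union of projective manifolds. The two pull-backs of $\Omega_\lambda$ to $(Y_1)_\Gamma$ coincide. The two pull-backs of $(\omega_j)$ differ by a permutation on each component, by Lemma \ref{funct}. So the two pull-backs of each of our functions have the same germ at every point over $F$.

By properness, the functions are constant on the fibers of $\nu$ over a neighborhood of $F$, and they descend continuously. The graph of $f_{V,F}$ or $f_{\sigma,F}$ is the image of an analytic set under a proper map. It is therefore analytic, which gives the last claim.
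\end{pf}

\begin{coro}\label{twist}
For $V\in\cV$ and $|\lambda|=1$, there is $V_\lambda\in\cV$ whose pull-back to every $Z$ is $(V,D^\lambda)$.
\end{coro}

\begin{pf}
Take $W=X$ and let $F$ run over the points of $X_\Gamma$. The $P_F(\cdot,\lambda)$ are local trivializations of the topological bundle $V$. Their transition functions are locally constant on $Y_\Gamma$, hence on $X_\Gamma$. They define a $\Gamma$-invariant flat structure, and so a local system $V_\lambda$ on $X$. It does not change if we add a component $Z$ to $Y$, which gives the claim on pull-backs.

Write $V_x=A^n$. By Chevalley's theorem, the complex algebraic group $G(A)\subset GL(V_x)$ is the stabilizer of a line in some tensor construction. This line defines a local subsystem. Its pull-back to $Y$ is preserved by $D^\lambda$, so it is also flat for $V_\lambda$. Thus $V_\lambda$ has monodromy in $G(A)$, and \eqref{spec} applies.
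\end{pf}

\subsection{Isotropic and null vectors}

\begin{defi}
Let $v$ be a tangent vector to $Z$ on which the spectral forms of all non-archimedean specializations vanish. We call $v$ \emph{isotropic} if $\theta_V(v)$ is nilpotent for all $V\in\cV$, and \emph{null} if $\theta_V(v)=0$ for all $V\in\cV$. A disc in $Z$ or $Z_\Gamma$ is isotropic or null if its tangent vectors are.
\end{defi}

For $p:Z'\to Z$, a vector $v$ is isotropic or null exactly when $dp(v)$ is. Both conditions are Zariski closed in the tangent bundle. So on a given $Z$ they can be tested with one $V$ and finitely many non-archimedean specializations. Every disc in a compact analytic subset of $Z_\Gamma$ is null, by functoriality.

\begin{lem}\label{vhs}
The group $\Gamma_Z$ is bounded if and only if all tangent vectors to $Z$ are isotropic. In that case the semisimplification of $V|_Z$ underlies a polarized complex variation of Hodge structure, for every $V\in\cV$.
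\end{lem}

\begin{pf}
Boundedness is equivalent to the vanishing of all spectral forms. Assume that it holds. By Corollary \ref{twist} and Lemma \ref{discrete}, the traces of $V_\lambda|_Z$ are algebraic integers. They are continuous in $\lambda$, hence constant.

The semisimplification of $V_\lambda|_Z$ corresponds to the Higgs bundle $(U,\bar\partial,\lambda^{-1}\theta_U)$. So these Higgs bundles are all isomorphic. By \cite[Lemma 4.1, Corollary 4.2]{Sim1}, $U$ underlies a variation of Hodge structure and $\theta_U$ is nilpotent. Hence $\theta_V$ is nilpotent too.
\end{pf}

\section{Rationality lemma}

Let $\Pi(Z)\subset H^1(Z,\R)$ be the span of the classes $\log|\det\tau|$. Here $\tau$ runs over the $\pi_1(Z)$-subrepresentations of specializations over $\C$ and over non-archimedean local fields.

\begin{theo}\label{rat}
The subspace $\Pi(Z)$ is defined over $\Q$ and is a Hodge substructure.
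\end{theo}

\subsection{Reduction to finitely many characters}

The $\pi_1(Z)$-invariant subbundles of $R^n$ are parametrized by a closed subscheme of a union of Grassmannians over $\mathrm{Spec}\,R$. Stratify it by finitely many integral affine schemes $\mathrm{Spec}\,B_i$. The determinant of the tautological subbundle gives characters $\chi_i:\pi_1(Z)\to B_i^\times$.

Over any field, the determinants of subrepresentations of specializations are exactly the images of the $\chi_i$ under homomorphisms from the $B_i$ to that field. Put
\[
N=\bigcap_i\ker\chi_i\subset H_1(Z,\Z).
\]

\begin{lem}\label{ann}
$\Pi(Z)$ is the annihilator of $N$.
\end{lem}

\begin{pf}
Fix $i$ and let $L$ be the image of $\chi_i$. We must show that the functions $\log|\cdot|$, for homomorphisms from $B_i$ to $\C$ or to non-archimedean local fields, have no common kernel in $L\otimes\R$.

The non-archimedean ones are integer valued up to scale. So their common kernel is $L_0\otimes\R$, where $L_0$ is their common kernel in $L$. By Lemma \ref{integral}, the elements of $L_0$ are integral over $\Z$. In characteristic $p$, this makes $L_0$ finite.

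In characteristic zero, $L_0$ is a group of units in a number field contained in $B_i\otimes\Q$. Every complex embedding of that field extends to $B_i\otimes\Q$. By Dirichlet's unit theorem, the logarithmic embedding is injective on $L_0\otimes\R$.
\end{pf}

\subsection{Arithmetic argument}

We use Faltings' theorem in the following form \cite{Fal}. Let $A$ be an abelian variety over a finitely generated field $L$ of characteristic zero. The $\Z_\ell$-algebra generated by $\mathrm{Gal}(\bar L/L)$ in $\End(T_\ell A)$ has finite index in the commutant of $\End_L(A)$. It equals this commutant for almost all $\ell$.

\medskip
\noindent{\bfseries Proof of Theorem \ref{rat}:}
Choose the base point of $X$ to be the image of that of $Z$. Choose a finitely generated field $L\subset\C$ over which the following are defined: the pointed morphism $Z\to X$, the Albanese map $Z\to A$, and all endomorphisms of $A$. The group $\mathrm{Gal}(\bar L/L)$ acts compatibly on the profinite completions $\widehat{\pi}_1(Z)$ and $\widehat\pi$, and on $H_1(A,\widehat\Z)$. This holds for singular $X$ as well \cite[Exp.~X, XII]{SGA}.

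We claim that the set of specializations over finite fields is stable under every continuous automorphism $\alpha$ of $\widehat\pi$. Such a specialization factors through $R/\mathfrak m$ for a maximal ideal $\mathfrak m$. Let $B$ be the completion of $R$ at $\mathfrak m$. The map $R\to R\otimes k$ is injective and $B$ is flat over $R$, so $B\to B\otimes k$ is injective. Since $B$ is profinite, the specialization $\rho_B$ extends to $\widehat\pi$. By \eqref{spec}, $(\rho_B\circ\alpha)|_\pi$ is again a specialization. Reduction modulo $\mathfrak m$ proves the claim.

Let $\widehat N\subset H_1(Z,\widehat\Z)$ be the common kernel of the determinants of the $\pi_1(Z)$-subrepresentations of specializations over finite fields. It is closed, and it is Galois stable by the claim. Each $B_i$ embeds in the product of its finite residue fields. Hence
\[
\widehat N\cap H_1(Z,\Z)=N.
\]

Let $\mathfrak C$ be the commutant of $\End(A)$ in $\End(H_1(A,\Z))$. By Faltings' theorem, there is an integer $m\ge1$ such that $m\mathfrak C$ preserves the image of $\widehat N$ in $H_1(A,\widehat\Z)$. Now $H_1(A,\Z)$ is $H_1(Z,\Z)$ modulo its finite torsion subgroup. So $\mathfrak C$ preserves $N\otimes\Q$.

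The complex structure of $H_1(A,\R)$ commutes with $\End(A)$, so it lies in $\mathfrak C\otimes\R$. It therefore preserves $N\otimes\R$, and Lemma \ref{ann} concludes the proof.
\hfill$\Box$

\medskip
We shall use the following observation twice.
\begin{itemize}
\item[$(*)$] If all holomorphic forms in a rational Hodge substructure of $H^1(Z)$ vanish on a Zariski dense disc, the substructure is zero.
\end{itemize}
Indeed, the map from $Z$ to the corresponding quotient of the Albanese variety is constant on the disc, hence constant.

\begin{coro}\label{det}
If $Z$ contains a Zariski dense isotropic disc, then $\Pi(Z)=0$.
\end{coro}

\begin{pf}
Each $\log|\det\tau|$ is a real multiple of the class of $\re\alpha$, for a holomorphic form $\alpha$ that vanishes on isotropic vectors. This $\alpha$ is a sum of spectral forms in the non-archimedean case, and is $\mathrm{tr}\,\theta_\tau$ in the complex case. Apply Theorem \ref{rat} and $(*)$.
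\end{pf}

\section{Algebraicity of null discs}

\subsection{A Lefschetz lemma}

The next lemma is a variant of Simpson's theorem \cite{Sim2}; compare \cite{Eys,BBT}.

Let $Z\to Z_1$ be a surjection with connected fibers onto a normal projective variety of dimension $e+1$. Let $\omega_1,\dots,\omega_e$ be pulled back from holomorphic one-forms on an abelian variety to which $Z_1$ maps. Let $Z_1^\circ\subset Z_1$ be a smooth dense Zariski open set over which $Z\to Z_1$ is smooth and on which the $\omega_j$ are pointwise independent. Let $g:\wt Z\to\C^e$ be a primitive of $(\omega_j)$. Write $\Phi_c$ for the part of $g^{-1}(c)$ lying over $Z_1^\circ$; it is a complex manifold.

\begin{lem}\label{lef}
Assume that $Z_1^\circ$ meets every irreducible component of every fiber of every local primitive of $(\omega_j)$ on $Z_1$. Then $\Phi_c$ is non-empty and connected for almost all $c\in\C^e$.
\end{lem}

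\begin{pf}
\emph{Local step.} Let $g_1$ be the local primitive vanishing at a point $z_1\in Z_1$. Its fibers are curves. Choose a function $t$ such that $(g_1,t)$ is a finite surjection from a small connected neighborhood $U_1$ of $z_1$ onto $B\times\mathbb D$. Here $B$ is a ball, $\mathbb D$ is a disc, and $z_1$ is the only point over the origin.

Consider the points of $U_1$ that lie outside $Z_1^\circ$ or at which $(g_1,t)$ is not a local isomorphism. Their image is analytic. By hypothesis it does not contain $\{0\}\times\mathbb D$. After shrinking, it lies in the zero set $\Sigma$ of a reduced Weierstrass polynomial in $t$, and $\Sigma$ misses $B\times\{t_0\}$ for some $t_0\in\mathbb D$. Let $B^\circ\subset B$ be the complement of the discriminant.

Call a connected component $\wt U$ of the preimage of $U_1$ in $\wt Z$ a \emph{chart}. On it $g-g_1$ is constant. By Ehresmann's theorem, $\wt U\to B\times\mathbb D$ is a fiber bundle over the complement of $\Sigma$. That complement is a fiber bundle over $B^\circ$.

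Let $\wt U^\circ$ be the part of $\wt U$ over $(B^\circ\times\mathbb D)\setminus\Sigma$. Then $\wt U^\circ\to B^\circ$ is a fibration. Its total space is connected, being the complement of a proper analytic subset in a connected manifold. It has a section, because the contractible set $B\times\{t_0\}$ lifts to $\wt U$. So its fibers are connected. They are dense in the corresponding sets $\Phi_c\cap\wt U$. We conclude:
\begin{itemize}
\item $g(\wt U)$ is a ball;
\item $\Phi_c\cap\wt U$ is non-empty and connected for almost all $c\in g(\wt U)$;
\item $g^{-1}(B')\cap\wt U$ is connected for every ball $B'\subset g(\wt U)$.
\end{itemize}

\emph{Global step.} Cover $Z_1$ by finitely many sets $U_1$ as above, and call their charts large. Choose a second finite family, whose charts we call small, with two properties. First, two of its members that meet lie in a common member of the first family. Second, the parts of its members over the concentric balls of half the radius still cover $Z_1$.

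Then there is $\epsilon>0$ with the following property. For every ball $B'\subset\C^e$ of radius less than $\epsilon$ and every $z\in g^{-1}(B')$, some small chart $\wt U\ni z$ has $g(\wt U)\supset B'$.

Let $c\in B'$ avoid the exceptional sets of our countably many charts. Assign to $z$ the component of $\Phi_c$ containing $\Phi_c\cap\wt U$. Two choices of $\wt U$ lie in one large chart, so this assignment is well defined. It is locally constant on $g^{-1}(B')$, and it assigns to a point of $\Phi_c$ its own component. So
\[
\pi_0(\Phi_c)\to\pi_0(g^{-1}(B'))
\]
is injective. It is surjective because $g^{-1}(B')\cap\wt U$ is connected and meets $\Phi_c$.

It follows that inclusions of such balls induce bijections between the sets $\pi_0(g^{-1}(B'))$. These sets therefore define a covering space of $\C^e$, which is necessarily trivial. The connected space $\wt Z$ maps continuously to this covering and meets every sheet. So there is exactly one sheet.
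\end{pf}

\subsection{Isotropic discs}

\begin{prop}\label{iso}
If $Z$ contains a Zariski dense isotropic disc, then $\Gamma_Z$ is bounded.
\end{prop}

\begin{pf}
By Lemma \ref{vhs} we must show that all vectors are isotropic, and we may pass to a generically finite cover. So we may assume that isotropy is defined by the vanishing of finitely many holomorphic one-forms $\omega_j$. These are spectral forms and eigenvalues of one Higgs field $\theta_V$.

Let $A$ be the quotient of the Albanese variety by the largest abelian subvariety on which all $\omega_j$ vanish, and let $a:Z\to A$ be the natural map. For any $Z'\to Z$, the $\omega_j$ all vanish on $Z'$ if and only if $a$ is constant on $Z'$. It is enough to prove that $a$ is constant on every isotropic disc.

Suppose not. Among the isotropic discs on which $a$ is non-constant, choose one whose image in $A$ has Zariski closure of least dimension $d$. Replace $Z$ by a resolution of the Zariski closure of this disc, and lift a smaller disc to it. Let $Z\to Z_1\to A$ be the Stein factorization, so that $\dim Z_1=d\geq1$. By minimality:
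\begin{equation}\label{dense}
\text{every non-constant disc in $Z_1$ killing all $\omega_j$ is Zariski dense.}
\end{equation}

Let $\omega_1,\dots,\omega_e$ be a maximal subfamily independent over $\C(Z_1)$. Then $1\le e<d$, because the $\omega_j$ are not all zero and they vanish on a Zariski dense disc.

The other forms are combinations of these with constant coefficients, by an argument familiar from Ax's theorem \cite{Ax}. Write $\omega_j=\sum_{i\le e}r_i\omega_i$ with $r_i$ rational. Since the forms are closed, $dr_i\wedge\omega_1\wedge\dots\wedge\omega_e=0$. So $r_i$ is constant on the dense disc, and hence constant.

Choose $Z_1^\circ$ as in Lemma \ref{lef}. Every component of a fiber of a local primitive of $(\omega_1,\dots,\omega_e)$ has dimension at least $d-e\ge1$. By \eqref{dense} it meets $Z_1^\circ$. If $d-e\ge2$, some hyperplane section of $Z_1$ contains a non-constant disc of such a fiber, against \eqref{dense}. So $d=e+1$, and Lemma \ref{lef} gives a non-empty connected $\Phi_c$.

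Let $\sigma$ be any non-archimedean specialization, and $u$ a harmonic map for $(\sigma|_Z)^{ss}$. The tangent vectors to $\Phi_c$ are isotropic, so $u$ is constant on $\Phi_c$. The commutator subgroup of $\pi_1(Z)$ preserves $g$, hence preserves $\Phi_c$. It therefore fixes a point of the building. So it is bounded in every absolutely irreducible constituent $\tau$ of $\sigma|_Z$.

Let $\gamma\in\pi_1(Z)$, and let $r$ be the least absolute value of an eigenvalue of $\tau(\gamma)$. Consider the non-zero subspace
\[
\{v:\ \limsup_m\|\tau(\gamma)^mv\|^{1/m}\le r\}.
\]
It is invariant under every $\gamma'\in\pi_1(Z)$, because $\gamma^m\gamma'=[\gamma^m,\gamma']\gamma'\gamma^m$ and the commutators are bounded. So it is the whole space, and all eigenvalues of $\tau(\gamma)$ have absolute value $r$. Corollary \ref{det} gives $|\det\tau(\gamma)|=1$, so $r=1$.

Thus $\Gamma_Z$ is bounded. By Lemma \ref{vhs} all $\omega_j$ vanish on $Z$, which contradicts $e\ge1$.
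\end{pf}

\subsection{Null discs}

\begin{prop}\label{null}
If $Z$ contains a Zariski dense null disc, then $\Gamma_Z$ is finite. Consequently, for any $Z$, every null disc in $Z_\Gamma$ lies in a compact irreducible analytic subset.
\end{prop}

\begin{pf}
By Proposition \ref{iso}, $\Gamma_Z$ is bounded. Choose $V$ as in Lemma \ref{discrete}. By Lemma \ref{vhs}, the semisimplification $U$ of $V|_Z$ is a variation of Hodge structure, and its monodromy is discrete.

Its period map thus descends to a holomorphic map from $Z$ to a complex space. The differential is given by $\theta_U$, so this map is constant on the disc. Its fibers are algebraic by Chow's theorem, so it is constant. The monodromy of $U$ is then discrete and lies in a compact group, so it is finite. After a finite \'etale cover, we may assume that $V|_Z$ is unipotent.

For $\alpha\in H^1(Z,\C)$, let $E_\alpha$ be the corresponding extension of the trivial rank one local system by itself. Let $\Lambda$ be the span of those $\alpha$ for which $E_\alpha$ is a subquotient of $V'|_Z$ for some $V'\in\cV$. This space is stable under $\mathrm{Aut}(\C)$, so it is defined over $\Q$.

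The harmonic representative of $\alpha$ gives a normal form of $E_\alpha$, with Higgs field $\alpha^{1,0}$ and with $\theta'=0$. Hence $(E_\alpha,D^{-1})$, the member $\lambda=-1$ of the loop, has class $\alpha^{0,1}-\alpha^{1,0}$. By Corollary \ref{twist} this class lies in $\Lambda$. So $\Lambda$ is a Hodge substructure.

The forms $\alpha^{1,0}$ vanish on null discs, so $\Lambda=0$ by $(*)$. A non-trivial unipotent local system has a subquotient $E_\alpha$ with $\alpha\ne0$. So $V|_Z$ is trivial. Since $\Gamma_Z\to GL(V_x)$ is proper, $\Gamma_Z$ is finite.

For the last claim, apply this to a resolution of the Zariski closure of the image of the disc in $Z$. The preimage of that closure in $Z_\Gamma$ then has compact irreducible components, and the disc lies in one of them.
\end{pf}

\section{Construction of the Shafarevich morphism}

\subsection{Preliminary considerations}

Let $W\to X$ be a morphism from a complete variety. Call two points of $W_\Gamma$ \emph{equivalent} if they lie in a connected compact analytic subset. Such subsets are complete varieties, so equivalent points are joined by finite chains of compact curves.

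The space $W_\Gamma$ contains no infinite chain if and only if every class is a compact analytic set. One direction is clear. For the other, run a chain through a countable dense subset of a class. If this chain lies in a compact analytic set, the class is a connected component of that set.

The next lemma is a form of the theorem of Lasell and Ramachandran \cite{LR}. Versions over fields are in \cite{BBT,DY,Liu}; the proof in \cite{Liu} also uses Simpson's normal form.

\begin{lem}\label{nochain}
If $W$ is normal, every class in $W_\Gamma$ is a compact analytic set.
\end{lem}

\begin{pf}
We may assume that $W$ is connected. A projective resolution $Z\to W$ has connected fibers, so the classes in $W_\Gamma$ are the images of those in $Z_\Gamma$. Let $E$ be a class in a component $\widehat Z$ of $Z_\Gamma$.

Let $T\subset Z$ be the Zariski closure of the image of $E$. Let $\widehat T$ be the component of its preimage that contains $E$. The stabilizer $\Gamma'$ of $\widehat T$ is the image of $\pi_1(T)$. It is finitely generated and acts cocompactly on $\widehat T$.

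By (H4), each $s_\sigma$ contracts the image of every compact irreducible analytic subset of $\widehat Z$. So $s_\sigma$ is constant on $T$. Hence $\Gamma'$ is bounded, and all spectral forms vanish on discs in $T$.

Choose $V\in\cV$ large enough to test nullity on $Z$ and to make $\Gamma'\to GL(V_x)$ proper (Lemma \ref{discrete}). The psh function $\varphi$ of Lemma \ref{psh} is constant on $E$. The Gram matrix of a flat frame is equivariant, so it defines a proper map on $\widehat T$. Therefore $E$ is relatively compact.

By Corollary \ref{twist}, all $V_\lambda$ are trivial on $\widehat Z$. So for $z\in E$, the germ $P_z$ extends to a solution $P$ on all of $\widehat Z$. It is constant along null discs, so $P=1$ on $E$ and on its closure.

Let $y$ be a point of this closure. Then $P=P_y$ near $y$. So near $y$, the class $E$ is contained in the analytic set $\Sigma=\widehat T\cap\{f_y=0\}$. Discs in $\Sigma$ are null by Lemma \ref{birkhoff}. By Proposition \ref{null}, a connected neighborhood of $y$ in $\Sigma$ lies in one class, which must be $E$. Thus $E$ is closed and analytic.
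\end{pf}

\subsection{The Cartan--Remmert reduction}

Assume now that $W$ is seminormal and that $W_\Gamma$ contains no infinite chain.

On a projective resolution of $W$, choose $V\in\cV$ and non-archimedean specializations $\sigma_1,\dots,\sigma_l$ that test nullity. Pass to a generically finite cover of each component on which their spectral forms are single valued. This gives $\nu:Y\to W$. Fix a hermitian metric on $V$ over $Y$, and put
\[
\beta=|\theta_V|^2+\sum|\omega_j|^2,
\]
where the sum runs over the spectral forms of all the $\sigma_i$. This is a semipositive hermitian form on $Y$, which vanishes exactly on null vectors.

For a class $F$, Lemma \ref{descent} gives a holomorphic map
\[
f_F=(f_{V,F},f_{\sigma_1,F},\dots,f_{\sigma_l,F})
\]
defined near $F$ and vanishing on $F$. By Lemma \ref{birkhoff} and the formula for $f_{\sigma,F}$, we have near $\nu^{-1}(F)$
\begin{equation}\label{dom}
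|d(f_F\circ\nu)|^2\le C\beta .
\end{equation}
So $f_F\circ\nu$ is constant along null discs. Conversely, a disc along which it is constant is null. This follows from Lemma \ref{birkhoff} and the fact that the first $n$ power sums determine an unordered $n$-tuple.

\begin{prop}\label{sh}
The set $S$ of classes is a reduced complex space, and the quotient map $r:W_\Gamma\to S$ is proper and holomorphic. The group $\Gamma$ acts on $S$ properly discontinuously and cocompactly. Each $f_F$ descends to a holomorphic map near the point $F\in S$, and this point is isolated in its zero set.
\end{prop}

\begin{pf}
A germ of disc in $f_F^{-1}(0)$ lifts to a null disc in $Y_\Gamma$. By Proposition \ref{null} it lies in one class. So $F$ is a connected component of $f_F^{-1}(0)$. As $F$ is compact, it has arbitrarily small neighborhoods $U$ such that $f_F$ maps $U$ properly to a ball, with zero set $F$.

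Let $F'$ be a class meeting $U$. Germs of discs in $F'$ lift to null discs, so $f_F$ is locally constant on $F'\cap U$. A connected component of $F'\cap U$ is thus a closed subset of a compact fiber. It is open and closed in $F'$, so it equals $F'$. Conversely, each connected component of a fiber lies in one class.

So the fibers of the Stein factorization of $f_F|_U$ are exactly the classes that meet $U$. These Stein factorizations glue, with structure sheaf $r_*\cO$. The result is Hausdorff because the $U$ can be taken arbitrarily small. The claim on the action holds because $r$ is proper, surjective and equivariant.
\end{pf}

The induced map $W\to S/\Gamma$ is the Shafarevich morphism.

\subsection{Stein property}

We use three classical results. A space with a continuous strictly psh exhaustion is Stein \cite{Nar}. A continuous function is psh if it is subharmonic along every disc \cite{FN}. The source of a finite surjective holomorphic map is Stein if and only if the target is \cite[\S73]{Kaup}.

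\begin{lem}\label{stein}
Let a finitely generated group $\Gamma$ act properly discontinuously and cocompactly on a reduced complex space $S'$. Let $\varphi\ge0$ be continuous on $S'$. Suppose that each $s\in S'$ has a neighborhood carrying a continuous function $\psi\ge0$, with an isolated zero at $s$, such that $\varphi\circ\gamma-\psi$ is psh there for all $\gamma\in\Gamma$. Then $S'$ is Stein.
\end{lem}

\begin{pf}
Given $s$, choose a smaller relatively compact neighborhood $U$ and $\epsilon>0$ with $\psi\ge4\epsilon$ on $\partial U$. Choose a strictly psh function $q$ near $\bar U$ with $0\le q\le\epsilon$. Put $w=2\epsilon-\psi+q$. Then $w(s)>0$, we have $w\le-\epsilon$ on $\partial U$, and every $\varphi\circ\gamma+w$ is strictly psh.

Choose finitely many such $(U_i,w_i,\epsilon_i)$ so that the translates of the sets $\{w_i>0\}\subset U_i$ cover $S'$. Let $|\gamma|$ denote word length. There is $C$ such that $\bigl||\gamma|-|\gamma'|\bigr|\le C$ whenever $\gamma\bar U_i$ meets $\gamma'\bar U_j$. Fix $\kappa>0$ with $\kappa C<\min\epsilon_i$, and set
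\[
\Psi(y)=\varphi(y)+\max\bigl\{w_i(\gamma^{-1}y)+\kappa|\gamma|\ :\ y\in\gamma\bar U_i\bigr\}.
\]
A term with $y\in\gamma\,\partial U_i$ is strictly smaller than any term with $w_j(\gamma'^{-1}y)>0$. So $\Psi$ is locally the maximum of finitely many continuous strictly psh functions. It is at least $\kappa|\gamma|$ on $\gamma\{w_i>0\}$, so it is an exhaustion.
\end{pf}

\begin{prop}\label{Sstein}
The space $S$ of Proposition \ref{sh} is Stein.
\end{prop}

\begin{pf}
Let $Y_\Gamma\to S'\to S$ be the Stein factorization of $r\circ\nu$. The map $S'\to S$ is finite and surjective, so it suffices to treat $S'$.

On each component of $Y_\Gamma$, add the function of Lemma \ref{psh} to large multiples of the functions $d(u_i,o)^2$. Here $u_i$ is a harmonic map for the semisimplification of $\sigma_i$ on the corresponding component of $Y$. By (H3) and Lemma \ref{funct}, we obtain a continuous $\varphi\ge0$ on $Y_\Gamma$ with $\Delta\varphi\ge\beta$ along every disc. Being psh, it descends to a continuous function on $S'$.

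The form $\beta$ comes from $Y$, so also $\Delta(\varphi\circ\gamma)\ge\beta$ for all $\gamma\in\Gamma$. Let $s\in S'$ lie over the class $F$, and put $\psi=|f_F|^2/C$ with $C$ as in \eqref{dom}. Then $\psi$ has an isolated zero at $s$. By \eqref{dom}, every $\varphi\circ\gamma-\psi$ is psh on the preimage in $Y_\Gamma$ of a fixed neighborhood of $s$. Since germs of discs lift, it is psh on that neighborhood. Lemma \ref{stein} applies.
\end{pf}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{univ}}

The absence of infinite chains is necessary for holomorphic convexity. For seminormal $W$ it is sufficient, by Propositions \ref{sh} and \ref{Sstein}. This is (a). Together with Lemma \ref{nochain} it gives (b).

For (c), a Stein space contains no compact curve. Conversely, suppose that $W_\Gamma$ contains none, and let $W'\to W$ be the seminormalization. All classes in $W'_\Gamma$ are points. So $W'_\Gamma$ coincides with the Stein space $S$ attached to it. The map $W'_\Gamma\to W_\Gamma$ is finite and surjective, so $W_\Gamma$ is Stein.

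For Corollary \ref{univ}, take $k=\Z$ and $G=GL_n$. Then $H$ is finite, and $\wt X\to X_\Gamma$ is a finite covering. Classes and compact curves in $X_\Gamma$ are images of classes and compact curves in $\wt X$. So if $\wt X$ has no infinite chain, or no compact curve, the same holds for $X_\Gamma$. Finally, holomorphic convexity and the Stein property pass from $X_\Gamma$ to $\wt X$.
\hfill$\Box$

\subsection{Proof of Theorem \ref{example}}

Let $E$ be an elliptic curve with Weierstrass function $\wp$, and let $Y=E\times\P^1$. Consider the finite morphism
\[
p:Y\to\mathrm{Sym}^2\P^1=\P^2,\qquad(z,w)\mapsto\{\wp(z),w\}.
\]
The kernel $\mathcal A$ of $d:p_*\cO_Y\to p_*\Omega^1_{Y/\P^2}$ is a coherent sheaf of $\cO_{\P^2}$-algebras. Put $X=\mathrm{Spec}\,\mathcal A$. It is irreducible, reduced and finite over $\P^2$, so it is a projective surface.

The analytic stalk of $\mathcal A$ at a point $b$ is a product of local rings, one for each point of $p^{-1}(b)$. So the finite map $Y\to X$ is bijective, hence a homeomorphism. Thus $\pi_1(X)=\Z^2$, and $\C\times\P^1\to\wt X$ is a holomorphic homeomorphism. The compact irreducible curves in $\wt X$ are the images of the lines $\{z\}\times\P^1$. They are pairwise disjoint, so there is no infinite chain.

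A holomorphic function on $\wt X$ pulls back to a function $h(z)$ on $\C\times\P^1$ whose differential vanishes on $\ker dp$. At the point $(z,\wp(z))$, for $z$ not a pole, this kernel contains $\partial_z-\wp'(z)\partial_w$. Hence $h'(z)=0$, and $h$ is constant.
\hfill$\Box$

\end{document}
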